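\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}^d}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\tP}{\widetilde P}
\newcommand{\tS}{\widetilde S}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness of weak solutions with bounded density]{Uniqueness of Weak Solutions with Bounded Density to the Compressible Navier--Stokes Equations}
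\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on the two dimensional torus a weak solution of the barotropic compressible Navier--Stokes equations with bounded density is determined by its initial data. The pressure law is only $C^1$, vacuum is allowed, and the initial velocity only has finite kinetic energy. No energy inequality and no bound on the divergence are assumed. We also prove that a solution with bounded density is unique among all Lions--Feireisl finite energy solutions, for every adiabatic exponent $\gamma>d/2$. For $d=2$ this holds if $u_0\in H^s$ for some $s>0$. For $d=3$ it holds if $u_0\in H^{1/2}$ and the solution is in a Prodi--Serrin class.
\end{abstract}
\maketitle

\section{Introduction}
We study the barotropic compressible Navier--Stokes system on $\T=(\mathbb R/\mathbb Z)^d$, $d\in\{2,3\}$,
\begin{equation}\label{CNS}
\begin{cases}
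\partial_t\rho+\dive(\rho u)=0,\\
\partial_t(\rho u)+\dive(\rho u\otimes u)+\nabla P(\rho)=\cL u:=\mu\Delta u+(\lambda+\mu)\nabla\dive u,
\end{cases}
\end{equation}
with $\mu>0$ and $\nu:=\lambda+2\mu>0$. The pressure law and the data are always assumed to satisfy
\begin{equation}\label{data}
P\in C^1([0,\infty)),\quad P(0)=0,\qquad 0\le\rho_0\in L^\infty,\quad \int_{\T}\rho_0=1,\quad \sqrt{\rho_0}\,u_0\in L^2 .
\end{equation}
When unbounded densities are considered, we also require that, for some $c,C>0$,
\begin{equation}\label{growth}
cz^\gamma\le P(z)\le Cz^\gamma\quad\text{for large }z,\qquad \gamma>d/2 .
\end{equation}
The pressure is never assumed to be monotone.

Two classical theorems govern uniqueness for homogeneous incompressible fluids. In two dimensions, Leray--Hopf solutions are unique \cite{Lad}. In three dimensions, a solution in a Prodi--Serrin class is unique among Leray--Hopf solutions \cite{Prodi,Serrin}. For incompressible fluids with variable density and $L^2$ velocity, the first statement was proved recently for densities bounded away from zero \cite{HSWZ,Sko,Wang} and for Lipschitz patches \cite{Vio}. We prove compressible versions of both statements, in which boundedness is the only information on the density.

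For \eqref{CNS} with $P=a\rho^\gamma$ and $\gamma>d/2$, finite energy solutions exist globally \cite{Lions,FNP}. They agree with a strong solution for as long as it exists \cite{Ger,FJN}, but these theorems need Sobolev regularity of the density of the strong solution. Solutions whose density is merely bounded were constructed for small energy \cite{Hoff95,Hoff02}, for short times \cite{Des,HY}, and in two dimensions for large bulk viscosity \cite{DM,LX}. Their uniqueness was first obtained for linear pressure laws \cite{Hoff06,DM}, or under striated regularity of the density \cite{DFP} (see \cite{FM} for heat conducting fluids). On the other side, for $d\ge3$ there are infinitely many distributional solutions with $3/4\le\rho\le5/4$ that start from rest \cite{HZ}, so some energy bound is needed. We work in the following classes.

\begin{definition}\label{def:sol}
A \emph{weak solution} on $[0,T]$ is a pair $(\rho,u)$ with $\rho\ge0$,
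\[
\rho,\;P(\rho),\;\rho|u|^2\in L^\infty(0,T;L^1),\qquad u\in L^2(0,T;H^1),
\]
which solves \eqref{CNS} in the sense of distributions with initial values $\rho_0$ and $\rho_0u_0$. It has \emph{bounded density} if $\rho\in L^\infty((0,T)\times\T)$.

Under \eqref{growth}, a weak solution is a \emph{finite energy solution} if two more conditions hold. First,
\[
\partial_t\beta(\rho)+\dive(\beta(\rho)u)=(\beta(\rho)-\rho\beta'(\rho))\dive u
\]
with initial value $\beta(\rho_0)$, for every $\beta\in C^1([0,\infty))$ that is constant for large arguments. Second, with $h(z):=z\int_1^zP(\zeta)\zeta^{-2}d\zeta$, for almost every $t$,
\begin{equation}\label{energy}
\int_{\T}\Big(\frac{\rho|u|^2}2+h(\rho)\Big)(t)+\int_0^t\!\!\int_{\T}\big(\mu|\nabla u|^2+(\lambda+\mu)|\dive u|^2\big)\le\int_{\T}\Big(\frac{\rho_0|u_0|^2}2+h(\rho_0)\Big).
\end{equation}
\end{definition}

The closest earlier result is due to Pescatore and Violini, who were the first to treat nonlinear pressure laws without any regularity of the density.

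\begin{theorem}[\cite{PV}]\label{thm:PV}
Let $d=2$, and let $(\rho_i,u_i)$, $i=1,2$, be weak solutions with bounded density and the same data. Suppose that both satisfy \eqref{energy} with equality, $\sqrt{\rho_i}u_i\in C_tL^2_x$ and $\dive u_i\in L^1_tL^\infty_x$. Suppose also that $u_2\in L^\infty_tH^1_x$ and $\sqrt{\rho_2}\dot u_2,\ \sqrt t\,\nabla\dot u_2\in L^2_tL^2_x$, where $\dot u_2=\partial_tu_2+u_2\cdot\nabla u_2$. Then the two solutions coincide.
\end{theorem}

Our first theorem removes every hypothesis except the boundedness of the densities.

\begin{theorem}\label{thm:A}
Let $d=2$ and assume \eqref{data}. Two weak solutions on $[0,T]$ with bounded density and the same data coincide.
\end{theorem}

In our second theorem the competing solution may have unbounded density, and the dimension may be three.

\begin{theorem}\label{thm:B}
Assume \eqref{data} and \eqref{growth}. Let $(r,U)$ be a weak solution on $[0,T]$ with bounded density. If $d=2$, assume $u_0\in H^s$ for some $s>0$. If $d=3$, assume that $u_0\in H^{1/2}$, that
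\begin{equation}\label{serrin}
U\in L^{q_0}(0,T;L^{p_0}),\qquad \frac2{q_0}+\frac3{p_0}=1,\quad 3<p_0\le\infty,
\end{equation}
and that $z\mapsto zP'(z)$ is locally Lipschitz on $[0,\infty)$. Then every finite energy solution $(\rho,u)$ with the same data coincides with $(r,U)$.

If $(\rho,u)$ is instead a weak solution with bounded density that satisfies \eqref{energy}, then \eqref{growth} and the condition on $zP'(z)$ can be dropped.
\end{theorem}

\begin{remark}
We add a few comments.
\begin{itemize}
\item[(i)] Theorem \ref{thm:B} covers $P=a\rho^\gamma$ for all $\gamma>d/2$. For these laws the global solutions of \cite{DM,LX} are therefore unique among all Lions--Feireisl solutions. So are the local solutions of \cite{Des,HY}, which have bounded density and belong to $L^\infty_tH^1_x\subset L^4_tL^6_x$.
\item[(ii)] The velocity spaces $L^2$ in Theorem \ref{thm:A} and $H^{1/2}$ in Theorem \ref{thm:B} are critical for the parabolic scaling.
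\item[(iii)] Two cases are not settled here. One is $d=2$ with $u_0$ only of finite energy \emph{and} a competitor with unbounded density. The other is $\gamma\le d/2$ with such a competitor (for $d=3$, existence is now known for $\gamma>4/3$ \cite{HPZ}). We also do not address whether the density stays bounded.
\end{itemize}
\end{remark}

\subsection{Strategy of the proof}
We compare a solution $(r,U)$ with bounded density with a competitor $(\rho,u)$. From \cite{PV} we take the intermediate pressure $\tP$, the splitting of the pressure difference into a compression part $j$ and a displacement part $x$, the correction of the test velocity by $\nabla\Delta^{-1}\tP$, and the use of time weights on $x$. Four further steps are needed.

\medskip\noindent\emph{Bounded density implies regularity.}
We regard the momentum equation as a linear equation with coefficients $(r,U)$, as in \cite{Hoff02,CDSV}. This equation has only one solution, and that solution satisfies Hoff's estimates \cite{Hoff95}. That a density bound, together with \eqref{serrin} when $d=3$, controls higher norms of \emph{strong} solutions is known from \cite{Des,HLX}.

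\medskip\noindent\emph{Comparison without a flow.}
Without a bound on $\dive u$ the competitor need not have a regular Lagrangian flow. We compare the flows of the mollified velocities, and we damp each trajectory by the accumulated difference of the two divergences. Damping weights were used for compactness by Bresch and Jabin \cite{BJ}. Here they make composition with the comparison map a contraction on every $L^k$. The displacement is measured in $L^p$ with $p\ge6$, which is what allows $d=3$.

\medskip\noindent\emph{Large densities.}
Only the internal energy of the region $\{\rho>2\sup r\}$ enters the relative energy. The mass of this region is bounded by $j^2$, which carries an extra factor $t$.

\medskip\noindent\emph{The initial time.}
For critical data the coefficients in the Gronwall inequality are not integrable at $t=0$. As in \cite{HSWZ}, they cause a loss of an arbitrarily small power of $t$. It is then enough to know in advance that the solutions differ by a fixed power of $t$. For $H^s$ data this follows by comparison with the truncated initial velocity. For $L^2$ data in two dimensions we obtain it from an $H^{-1}$ estimate of the momentum difference, which is the level of regularity used in \cite{Hoff06}.

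\subsection{Notation and conventions}
Integrals without a domain are over $\T$, and $\|\cdot\|_k$ is the norm of $L^k(\T)$. Implicit constants may depend on $T<\infty$, on $P,\mu,\lambda$, on the exponents, and on the assumed norms of the solutions. Differential inequalities are meant in the sense of distributions on $(0,T)$. We use the weakly continuous representatives of densities and momenta.

We write $(\nabla v)_{ik}=\partial_kv_i$, $\mathbb S(A)=\mu A+(\lambda+\mu)(\operatorname{tr}A)I$ and $a(v,w)=\int\mathbb S(\nabla v):\nabla w$. Thus $a(v,v)\ge\min(\mu,\nu)\|\nabla v\|_2^2$. We set $\cR f=\nabla\Delta^{-1}(f-\int f)$, $\cQ=\cR\dive$ and $W^{-1,p}=(W^{1,p'})^*$. For a field $f$, we write $f_n$ for its spatial mollification at scale $1/n$. Finally $\ell(z)=\log(e+1/z)$.

We fix $\vt\in(0,1/2]$, with $\vt=1/2$ if $d=3$, and put $q=2+2\vt$ and $p=q/\vt$. Then
\begin{equation}\label{exps}
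\frac1p+\frac1q=\frac12,\qquad 1-\frac4p=\frac{1-\vt}{1+\vt},\qquad H^1\subset L^p,\qquad \|f\|_q\le\|f\|_2^{1-\vt}\|f\|_p^{\vt}.
\end{equation}
The letter $b$ denotes a nonnegative function in $L^1(0,T)$. The letter $\Theta$ denotes an element of
\[
\cK:=\Big\{\Theta\ge0:\ \Theta\in L^1_{\rm loc}((0,T]),\ \int_s^T\Theta=o\big(\log\tfrac1s\big)\text{ as }s\to0\Big\}.
\]
Both may change from line to line. We have $b\,\ell(t)\in\cK$ by dominated convergence, and hence $\sqrt{b\,\ell(t)/t}\in\cK$ by Cauchy--Schwarz. Moreover $\exp(C\int_s^T\Theta)\lesssim s^{-\eps}$ for all $C,\eps>0$.

\subsection{Organization of the paper}
Section \ref{sec:reg} proves the regularity of solutions with bounded density. Section \ref{sec:press} constructs $\tP$, $j$ and $x$. The relative energy inequality is derived in Section \ref{sec:rel}, and the two theorems are proved in Section \ref{sec:main}. Auxiliary facts are collected in the appendix.

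\section{Regularity estimates}\label{sec:reg}
From now on $(r,U)$ is a weak solution with $0\le r\le M$, which satisfies \eqref{serrin} if $d=3$. We write $\dot f=\partial_tf+U\cdot\nabla f$. By \cite{DL}, $r$ is renormalized and belongs to $C([0,T];L^k)$ for all $k<\infty$. In particular
\[
\partial_tP(r)+\dive(P(r)U)=S:=(P(r)-rP'(r))\dive U .
\]
Following \cite{Hoff95,Has}, we introduce
\[
\Pi:=\nu^{-1}\cR P(r),\qquad W:=U-\Pi,\qquad G:=\nu\dive U-P(r).
\]
Then $\cL\Pi=\nabla P(r)$, and $\Pi$ is bounded in $W^{1,k}$ for all $k<\infty$. Since $\nu\partial_t\Pi=\cR S-\cQ(P(r)U)$, we have $\|\dot\Pi\|_2\lesssim\|U\|_{H^1}$. Hence $w=W$ solves
\begin{equation}\label{linear}
\partial_t(rw)+\dive(rw\otimes U)-\cL w=rf
\end{equation}
with $f=-\dot\Pi\in L^2(0,T;L^2)$.

\begin{lemma}\label{lem:linear}
Let $0\le s<T$, $f\in L^2(s,T;L^2)$ and $\sqrt{r(s)}\,w_s\in L^2$. Then \eqref{linear} has exactly one solution $w\in L^2(s,T;H^1)$ with $(rw)(s)=r(s)w_s$. For almost every $t$ it satisfies
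\begin{equation}\label{lin0}
\|\sqrt r\,w(t)\|_2^2+2\int_s^ta(w,w)\le\|\sqrt{r(s)}\,w_s\|_2^2+2\int_s^t\!\!\int rf\cdot w .
\end{equation}
If $w_s\in H^1$, then, uniformly in $s$,
\begin{equation}\label{lin1}
\sup_{(s,T)}\|\nabla w\|_2^2+\int_s^T\|\nabla^2w\|_2^2\lesssim\|\nabla w_s\|_2^2+\int_s^T\|f\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
We use twice the inequality
\begin{equation}\label{conv}
\Big|\int\cL\phi\cdot(U\cdot\nabla\phi)\Big|\le\eps\|\nabla^2\phi\|_2^2+C_\eps b\,\|\nabla\phi\|_2^2 ,
\end{equation}
where $b=\|\nabla U\|_2^2$ if $d=2$ and $b=\|U\|_{p_0}^{q_0}$ if $d=3$. For $d=2$, integration by parts bounds the left side by $C\|\nabla U\|_2\|\nabla\phi\|_4^2\lesssim\|\nabla U\|_2\|\nabla\phi\|_2\|\nabla^2\phi\|_2$. For $d=3$, it is at most $C\|U\|_{p_0}\|\nabla\phi\|_2^{1-3/p_0}\|\nabla^2\phi\|_2^{1+3/p_0}$. The inequality also holds for $U_n$, with the same $b$.

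\medskip\noindent\textit{Step 1: uniqueness.} Let $f=0$ and $w_s=0$. Then $\int rw=0$ for all times, and we let $\phi$ be the solution of $-\cL\phi=rw$ with zero mean. Since $rw\otimes U\in L^1_tL^2_x$, we have $\phi\in W^{1,1}_tH^1_x\cap L^2_tH^2_x$. Testing with $\phi$ gives
\[
\frac12\frac d{dt}a(\phi,\phi)+\|\sqrt r\,w\|_2^2=-\int\cL\phi\cdot(U\cdot\nabla\phi).
\]
As $\|\nabla^2\phi\|_2\lesssim\|\sqrt r\,w\|_2$, \eqref{conv} and Gronwall's lemma give $rw=0$. Then $\cL w=0$, so $w$ is constant in space, and therefore $w=0$.

\medskip\noindent\textit{Step 2: existence.} Let first $w_s\in H^1$. Put
\[
\varrho^n=r_n+\tfrac1n,\qquad D_n=\partial_t+U_n\cdot\nabla,\qquad e^n=\partial_t\varrho^n+\dive(\varrho^nU_n).
\]
By Lemma \ref{lem:comm}, $e^n\to0$ in $L^2_tL^{3/2}_x$. Take any $f^n\to f$ in $L^2_tL^2_x$ with $f^n\in L^2_tH^k_x$ for all $k$. The uniformly parabolic system
\begin{equation}\label{approx}
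\varrho^nD_nw^n-\cL w^n=\varrho^nf^n,\qquad w^n(s)=(w_s)_n,
\end{equation}
has a solution in $H^1(s,T;H^k)$ for all $k$. Multiplying by $D_nw^n$, we find
\[
\|\sqrt{\varrho^n}D_nw^n\|_2^2+\frac12\frac d{dt}a(w^n,w^n)=\int\cL w^n\cdot(U_n\cdot\nabla w^n)+\int\varrho^nf^n\cdot D_nw^n .
\]
The equation gives $\|\nabla^2w^n\|_2\lesssim\|\sqrt{\varrho^n}D_nw^n\|_2+\|f^n\|_2$. So \eqref{conv} yields \eqref{lin1} for $w^n$, with the additional term $\int_s^T\|\sqrt{\varrho^n}D_nw^n\|_2^2$ on the left.

From $\frac d{dt}\int\varrho^nw^n=\int e^nw^n+\int\varrho^nf^n$, \eqref{poinc} and Gronwall's lemma, $w^n$ is bounded in $L^\infty_tH^1_x$. The conservative form of \eqref{approx} and its energy identity contain the errors $e^nw^n$ and $e^n|w^n|^2$, which tend to zero in $L^1_{t,x}$. A weak limit therefore solves \eqref{linear} and satisfies \eqref{lin0} and \eqref{lin1}. General data are reached by density, using \eqref{lin0} for differences and \eqref{poinc}.
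\end{proof}

\begin{proposition}\label{prop:reg}
Let $d/2-1\le\sigma<1$, and assume $u_0\in H^\sigma$ if $\sigma>0$. Then $\dot U\in L^2_{\rm loc}((0,T];H^1)$, $r\dot U=\cL W$, and
\begin{equation}\label{hoff}
\begin{gathered}
t^{1-\sigma}\|U\|_{H^1}^2+t^{2-\sigma}\|\sqrt r\,\dot U\|_2^2\in L^\infty(0,T),\\
t^{-\sigma}\|U\|_{H^1}^2+t^{1-\sigma}\|\sqrt r\,\dot U\|_2^2+t^{2-\sigma}\|\dot U\|_{H^1}^2\in L^1(0,T).
\end{gathered}
\end{equation}
Moreover $(r,U)$ satisfies \eqref{energy} with equality.
\end{proposition}

\begin{proof}
\textit{Step 1.} Let $B(s)=1+\|\nabla W(s)\|_2^2$. We claim that $s^{-\sigma}B\in L^1(0,T)$. This is clear for $\sigma=0$. For $\sigma>0$, split $W_0=u_0-\Pi(0)\in H^\sigma$ at frequency $t^{-1/2}$ as $W_0^<+W_0^>$. Apply \eqref{lin1} to the data $(W_0^<,-\dot\Pi)$ and \eqref{lin0} to $(W_0^>,0)$. By uniqueness,
\[
\int_0^tB\lesssim t+t\|\nabla W_0^<\|_2^2+\|W_0^>\|_2^2 .
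\]
By Parseval's identity the right side is integrable against $t^{-1-\sigma}dt$, and the claim follows.

For almost every $s$, \eqref{lin1} gives $\sup_{(s,T)}\|\nabla W\|_2^2+\int_s^T\|\nabla^2W\|_2^2\lesssim B(s)$. Integrating against $s^{-\sigma}ds$ we obtain
\begin{equation}\label{first}
t^{1-\sigma}\|\nabla W\|_2^2\in L^\infty(0,T),\qquad t^{1-\sigma}\|\nabla^2W\|_2^2\in L^1(0,T).
\end{equation}

\medskip\noindent\textit{Step 2.} Fix such an $s$. Solve \eqref{approx} with $w_s=W(s)$ and $f^n=-D_n\Pi_n$, and put
\[
v^n=w^n+\Pi_n,\qquad z^n=D_nv^n,\qquad P_n=(P(r))_n,\qquad \Sigma^n=\mathbb S(\nabla v^n)-P_nI .
\]
Then $\varrho^nz^n=\cL w^n=\dive\Sigma^n$, and $v^n\rightharpoonup U$ in $L^2(s,T;H^1)$ by uniqueness. With $Q^n=\|\sqrt{\varrho^n}z^n\|_2^2$, the previous proof gives
\[
\sup_{(s,T)}\|\nabla w^n\|_2^2+\int_s^TQ^n\lesssim B(s),\qquad \|\nabla^2w^n\|_2^2\lesssim Q^n .
\]
We apply $\partial_t+\dive(\,\cdot\,U_n)$ to $\varrho^nz^n=\dive\Sigma^n$ and use $D_n\nabla v^n=\nabla z^n-\nabla v^n\nabla U_n$. This gives
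\begin{equation}\label{zeq}
\begin{gathered}
\partial_t(\varrho^nz^n)+\dive(\varrho^nz^n\otimes U_n)-\cL z^n=\dive F^n,\\
F^n=-\mathbb S(\nabla v^n\nabla U_n)+\Sigma^n\dive U_n-\Sigma^n(\nabla U_n)^T-(D_nP_n)I .
\end{gathered}
\end{equation}
By Lemma \ref{lem:comm}, $\|D_nP_n\|_2\lesssim\|\nabla U\|_2$.

Testing \eqref{zeq} with $z^n$ produces the error $\frac12\int e^n|z^n|^2\lesssim\|e^n\|_{3/2}\|z^n\|_{H^1}^2$. Since $U\in L^\infty(s,T;H^1)$ and $r\in C_tL^6_x$, Lemma \ref{lem:comm} shows that $e^n\to0$ in $L^\infty(s,T;L^{3/2})$. Using \eqref{poinc} we get, for large $n$,
\begin{equation}\label{Qn}
\frac d{dt}Q^n+c\|z^n\|_{H^1}^2\lesssim Q^n+\|F^n\|_2^2 .
\end{equation}
If $d=2$, Ladyzhenskaya's inequality and Young's inequality give
\[
\|F^n\|_2^2\lesssim(1+\|\nabla W\|_4^2)(1+\|\nabla w^n\|_4^2)\lesssim(1+\|\nabla W\|_2^2)(1+Q^n)+B(s)(1+\|\nabla^2W\|_2^2).
\]
If $d=3$, then
\[
\|F^n\|_2^2\lesssim(1+\|\nabla W\|_3^2)(1+\|\nabla w^n\|_6^2)\lesssim(1+\|\nabla W\|_2\|\nabla^2W\|_2)(1+Q^n).
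\]
In both cases the coefficient of $Q^n$ is in $L^1(0,T)$; for $d=3$ this follows from Step 1 with $\sigma=1/2$. Also $t\|\nabla^2W\|_2^2\in L^1(0,T)$. Multiplying \eqref{Qn} by $t-s$ and applying Gronwall's lemma, we obtain
\[
\sup_{(s,T)}(t-s)Q^n+\int_s^T\big(Q^n+(t-s)\|z^n\|_{H^1}^2\big)\,dt\lesssim B(s).
\]
Now $z^n\to\dot U$ in the sense of distributions. Hence $r\dot U=\cL W$, and the last bound holds with $\dot U$ and $\|\sqrt r\,\dot U\|_2^2$ in place of $z^n$ and $Q^n$. Integration against $s^{-\sigma}ds$, together with \eqref{first} and \eqref{poinc}, proves \eqref{hoff}.

\medskip\noindent\textit{Step 3.} For positive times we may multiply $r\dot U=\cL U-\nabla P(r)$ by $U$, which gives the kinetic energy balance. As $t\to0$, we have $\Pi(t)\to\Pi(0)$ uniformly, $r(t)\to\rho_0$ strongly and $rW\rightharpoonup\rho_0W_0$. Also $\limsup\|\sqrt r\,W\|_2\le\|\sqrt{\rho_0}W_0\|_2$ by \eqref{lin0}. With weak lower semicontinuity this gives $\|\sqrt r\,U\|_2\to\|\sqrt{\rho_0}u_0\|_2$. Adding \eqref{internal} yields the energy equality.
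\end{proof}

We set $\Lambda:=1+\|\nabla W\|_\infty$ and $\Gamma:=1+\|r\dot U\|_q$. Since $\nabla G=\cQ(r\dot U)$, for every $k<\infty$,
\begin{equation}\label{LamGam}
\|\nabla G\|_q\lesssim\Gamma,\qquad \|G\|_\infty+\|S\|_\infty+\|\dive U\|_\infty+\|\nabla U\|_k\lesssim\Lambda .
\end{equation}
We have $\|\nabla W\|_\infty\lesssim\|r\dot U\|_q$ if $d=2$, and $\|\nabla W\|_\infty\lesssim\|r\dot U\|_2^{1/2}\|r\dot U\|_6^{1/2}$ if $d=3$. Thus $\Lambda+\Gamma\lesssim1+\|\sqrt r\,\dot U\|_2^{1-\vt}\|\dot U\|_{H^1}^\vt$. Similarly $\|U\|_\infty\lesssim1+\|W\|_{H^1}^{1-\vt}\|W\|_{H^2}^\vt$. So \eqref{hoff} gives
\begin{equation}\label{weights}
t^{(1+\vt-\sigma)/2}(\Lambda+\Gamma)\in L^2(0,T),\qquad\text{and}\qquad \|U\|_\infty\lesssim t^{-1/2}\ \text{ if }\sigma=\vt .
\end{equation}
In three dimensions we need one more estimate.

\begin{lemma}\label{lem:third}
Let $d=3$ and $u_0\in H^{1/2}$, and let $zP'(z)$ be locally Lipschitz. Then $t\|\dot U\|_\infty\in L^2(0,T)$.
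\end{lemma}

\begin{proof}
Let $\Psi=1+|\nabla U|$. By \eqref{hoff} and \eqref{weights} with $\sigma=\vt=1/2$,
\[
\|\Psi\|_3+\|U\|_\infty\lesssim t^{-1/2},\qquad\|\Psi\|_6\lesssim t^{-3/4},\qquad t^{1/4}\|\Psi\|_6+t^{3/4}\|\dot U\|_{H^1}+t^{1/2}\Lambda\in L^2(0,T).
\]
Passing to the limit in \eqref{zeq} gives $\partial_t(r\dot U)+\dive(r\dot U\otimes U)-\cL\dot U=\dive F$. Each term of $F$ is either quadratic in $\nabla U$, or linear in $\nabla U$ with a factor $P(r)$ or $rP'(r)$.

The material derivative of $\nabla U$ is $\nabla\dot U-\nabla U\nabla U$. Those of $P(r)$ and $rP'(r)$ are $O(|\dive U|)$, by renormalization with smooth approximations of these Lipschitz functions. Since $\nabla U\in L^\infty_{\rm loc}((0,T];L^6)$, the commutator lemma of \cite{DL} justifies the product rule. Hence
\[
|F|\lesssim\Psi^2,\qquad |\partial_tF+\partial_k(U_kF)|\lesssim\Psi|\nabla\dot U|+\Psi^3 .
\]
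Put $\Pi'=(-\cL)^{-1}\dive F$. Then $\|\Pi'\|_{H^1}\lesssim\|F\|_2\lesssim t^{-1/2}\|\Psi\|_6$, and by $W^{1,6/5}\subset L^2$,
\[
\|\dot\Pi'\|_2\lesssim\|U\|_\infty\|F\|_2+\|\Psi\|_3\|\nabla\dot U\|_2+\|\Psi\|_3^2\|\Psi\|_6\lesssim t^{-1}\|\Psi\|_6+t^{-1/2}\|\nabla\dot U\|_2 .
\]
The field $W'=\dot U-\Pi'$ solves \eqref{linear} with $f=-\dot\Pi'$. Both $t^{3/4}\|W'\|_{H^1}$ and $t^{5/4}\|f\|_2$ are in $L^2(0,T)$. Integrating \eqref{lin1} against $s^{3/2}ds$ gives $t^{5/4}\|W'\|_{H^2}\in L^2(0,T)$. By Agmon's inequality, $t\|W'\|_\infty\in L^2(0,T)$. Finally,
\[
t\|\Pi'\|_\infty\lesssim t\|F\|_2^{1/2}\|F\|_6^{1/2}\lesssim t\|\Psi\|_3^{1/2}\|\Psi\|_6\Lambda^{1/2}\lesssim\big(t^{1/4}\|\Psi\|_6\big)^{1/2}\big(t^{1/2}\Lambda\big)^{1/2}\in L^2(0,T).\qedhere
\]
\end{proof}

\section{Pressure estimates}\label{sec:press}
In this section and the next, \eqref{growth} holds with $2\gamma'<p$, Proposition \ref{prop:reg} applies to $(r,U)$, and $(\rho,u)$ is a finite energy solution with the same data.

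Fix a smooth, concave, nondecreasing function $\chi$ with $\chi(z)=z$ on $[0,2M]$ and $\chi$ constant on $[4M,\infty)$. Set
\[
g:=\chi(\rho),\qquad m:=\int(\rho-g),\qquad \cH:=\int_{\{\rho>2M\}}\rho^\gamma,\qquad A:=\|\nu\dive u-P(g)-G\|_2 .
\]
Thus $A$ is the difference of the effective viscous fluxes. The renormalized equation gives
\begin{equation}\label{geq}
\partial_tg+\dive(gu)=S_g:=(g-\rho\chi'(\rho))\dive u,\qquad |S_g|\lesssim\mathbf 1_{\{\rho>2M\}}|\dive u|,\qquad m'=-\int S_g .
\end{equation}

\begin{lemma}\label{lem:press}
There are $\tP\in L^\infty_{t,x}$ and $\tS\in L^2_{t,x}$ with $\partial_t\tP+\dive(\tP u)=\tS$, and continuous functions $j,x\ge0$ on $[0,T]$, with the following properties. For almost every $t$,
\begin{equation}\label{static}
\begin{gathered}
m+|\{\rho>2M\}|\lesssim j^2,\qquad \|P(g)-\tP\|_2\lesssim j,\\
\|\tP-P(r)\|_{W^{-1,p}}\lesssim j+x,\qquad\|\tS-S\|_{W^{-1,p}}\lesssim A+\Lambda(j+x)+\Gamma x .
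\end{gathered}
\end{equation}
Moreover,
\begin{gather}
j'\lesssim A+\Lambda j+\Gamma x,\qquad x'\lesssim\|u-U\|_p+(\Lambda+\ell(x))x,\label{jx}\\
j(t)\lesssim\int_0^t(\|\nabla u\|_2+\|\nabla U\|_2),\qquad x(t)\lesssim t^{1/(2p)}.\label{crude}
\end{gather}
\end{lemma}

\begin{proof}
We work with the mollified velocities. Below, $o(1)$ denotes a function of time that tends to zero in $L^1(0,T)$ as $n\to\infty$, and $P_n=(P(r))_n$.

\medskip\noindent\textit{Step 1: the transfer operator.} Let $X_1$ and $X_2$ be the flows of $u_n$ and $U_n$. Put $\Phi=X_2\circ X_1^{-1}$, $J=\det\nabla\Phi$ and $d_t=\partial_t+u_n\cdot\nabla$. Then
\[
d_t\Phi=U_n\circ\Phi,\qquad d_tJ=-DJ,\qquad D:=\dive u_n-(\dive U_n)\circ\Phi .
\]
Write $D=D_+-D_-$. Define the weights $\omega$ and $\widehat\omega$ by
\[
d_t\omega=-D_+\omega,\qquad\omega(0)=1,\qquad\widehat\omega\circ\Phi=\omega/J .
\]
Since $d_t(\omega/J)=-D_-\omega/J$, both weights take values in $(0,1]$. A change of variables gives
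\begin{equation}\label{cov}
\int\omega\,f\circ\Phi=\int\widehat\omega f .
\end{equation}
Hence $\cT f:=\omega\,f\circ\Phi$ is a contraction on every $L^k$, and $\|\sqrt\omega D\|_2\lesssim\|\nabla u\|_2+\|\nabla U\|_2$. By the chain rule,
\begin{equation}\label{Teq}
\partial_t\cT f+\dive(u_n\cT f)=\cT\big(\partial_tf+\dive(fU_n)\big)-D_-\cT f .
\end{equation}
Let $\xi(z)=\operatorname{dist}(z,\Phi(z))<1$. Define
\[
\zeta_1=1-\omega,\quad\zeta_2=1-\widehat\omega,\quad\zeta_3=g_n-\cT r_n,\qquad j_n^2=m+\sum_{i=1}^3\|\zeta_i\|_2^2,\qquad x_n^p=\int\omega\xi^p .
\]
The $\zeta_i$ are uniformly bounded, and $j_n(0)=x_n(0)=0$.

\medskip\noindent\textit{Step 2: estimates at fixed time.} Since $\cT r_n\le M$,
\begin{equation}\label{bigset}
\mathbf 1_{\{\rho>2M\}}\lesssim\zeta_3^2+|g-g_n|^2 .
\end{equation}
Next, $|P(\cT r_n)-\cT P(r_n)|\lesssim\zeta_1$ and $\|P(r_n)-P_n\|_2=o(1)$. Therefore
\begin{equation}\label{PgT}
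\|P(g)-\cT P_n\|_2\lesssim j_n+o(1).
\end{equation}
For bounded $f$ and smooth $\phi$, \eqref{cov} gives
\[
\int(\cT f-f)\phi=\int\omega\,(f\circ\Phi)(\phi-\phi\circ\Phi)-\int\zeta_2f\phi .
\]
We use the maximal function inequality \eqref{maximal} as in \cite{CDL,PV}, then \eqref{cov} and $W^{1,p'}\subset L^2$. This yields
\begin{equation}\label{Tf}
\|\cT f-f\|_{W^{-1,p}}\lesssim\|f\|_\infty(j_n+x_n).
\end{equation}
In the same way $\|\sqrt\omega\,(G_n-G_n\circ\Phi)\|_2\lesssim x_n\|\nabla G\|_q$. Now
\[
\nu D=(\nu\dive u_n-P(g)-G_n)+(G_n-G_n\circ\Phi)+(P(g)-\cT P_n)-\zeta_1P_n\circ\Phi ,
\]
and so
\begin{equation}\label{Dest}
\|\sqrt\omega D\|_2\lesssim A+j_n+\Gamma x_n+o(1).
\end{equation}

\medskip\noindent\textit{Step 3: evolution.} The equations for $\omega$ and $\omega/J$ give
\[
\frac d{dt}\|\zeta_1\|_2^2=\int\zeta_1^2\dive u_n+2\int\zeta_1\omega D_+,\qquad
\frac d{dt}\|\zeta_2\|_2^2=\int\zeta_2^2\dive U_n+2\int(\zeta_2\circ\Phi)\,\omega D_- .
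\]
By \eqref{geq}, \eqref{Teq} and Lemma \ref{lem:comm}, $\partial_t\zeta_3+\dive(\zeta_3u_n)=S_g+D_-\cT r_n$ up to an error that tends to zero in $L^1_{t,x}$. Thus
\[
\frac d{dt}\|\zeta_3\|_2^2=-\int\zeta_3^2\dive u_n+2\int\zeta_3(S_g+D_-\cT r_n)+o(1).
\]
We bound the terms containing $S_g$, including $m'$, by \eqref{bigset}. Altogether,
\[
|(j_n^2)'|\lesssim\sum_i\int\zeta_i^2(|\dive u|+|\dive U|)+j_n\|\sqrt\omega D\|_2+o(1).
\]
By Cauchy--Schwarz this implies
\begin{equation}\label{jcrude}
|(j_n^2)'|\lesssim j_n(\|\nabla u\|_2+\|\nabla U\|_2)+o(1).
\end{equation}
Using instead $|\dive u|\lesssim|\nu\dive u-P(g)-G|+\Lambda$ and \eqref{Dest}, we get
\begin{equation}\label{jfine}
(j_n^2)'\lesssim j_n(A+\Lambda j_n+\Gamma x_n)+o(1).
\end{equation}
For the displacement we have
\[
(x_n^p)'=\int\omega\xi^p(\dive u_n-D_+)+p\int\omega\xi^{p-1}d_t\xi,\qquad|d_t\xi|\le|U_n\circ\Phi-u_n| .
\]
In particular $|(x_n^p)'|\lesssim\|u\|_{H^1}+\|U\|_{H^1}$. Moreover $\dive u_n-D_+\le(\dive U_n)\circ\Phi\lesssim\Lambda$. By \eqref{loglip} applied to $\Pi_n$, $|U_n\circ\Phi-U_n|\lesssim\xi(\Lambda+\log(e/\xi))$. H\"older's and Jensen's inequalities then give
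\begin{equation}\label{xfine}
(x_n^p)'\lesssim x_n^{p-1}\|u-U\|_p+(\Lambda+\ell(x_n))x_n^p .
\end{equation}

\medskip\noindent\textit{Step 4: the limit.} The functions $j_n^2$ and $x_n^p$ are equicontinuous. Along a subsequence, $j_n\to j$ and $x_n\to x$ uniformly. Then \eqref{jx} and \eqref{crude} follow from the bounds of Step 3.

Along a further subsequence, $\cT P_n\rightharpoonup\tP$ and $\cT S_n-D_-\cT P_n\rightharpoonup\tS$ in $L^2_{t,x}$. The equation for $\tP$ follows from \eqref{Teq} with $f=P_n$ and Lemma \ref{lem:comm}. Finally, \eqref{static} follows from \eqref{bigset}, \eqref{PgT}, \eqref{Tf} with $f=P_n$ and $f=S_n$, and \eqref{Dest}, by weak lower semicontinuity on each time interval.
\end{proof}

Suppose that $\Lambda\in\cK$ and $\int_0^t(\|\nabla u\|_2^2+\|\nabla U\|_2^2)\lesssim t^\sigma$ for some $\sigma\in[0,1)$. Then, for every $\eps>0$,
\begin{equation}\label{apriori}
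j(t)\lesssim t^{(1+\sigma)/2},\qquad x(t)\lesssim t^{(1+\sigma)/2-\eps}.
\end{equation}
The first bound is \eqref{crude}. For the second, \eqref{jx} and \eqref{poinc} give $x'\lesssim1+\|\nabla u\|_2+\|\nabla U\|_2+\Lambda x$. Hence, for small $\eps$,
\[
x(t)\lesssim s^{-\eps}x(s)+\int_s^t\tau^{-\eps}(1+\|\nabla u\|_2+\|\nabla U\|_2)\,d\tau .
\]
We let $s\to0$, using \eqref{crude}, and sum over dyadic intervals.

We measure the density difference by $y_k:=\|\Xi\|_k$, where $\Xi:=\cR(g-r)$.

\begin{lemma}\label{lem:y}
For $\phi,\psi\in H^1$ we have
\begin{gather}
y_q'\lesssim\|g(u-U)\|_q+(\Lambda+\ell(y_q))y_q+j^{1-4/p}(A+\Lambda j),\label{yq}\\
y_q(t)\lesssim\int_0^t\big(\|gu\|_q+\|rU\|_q+j^{1-4/p}\|\nabla u\|_2\big),\label{yqcrude}\\
\Big|\int(g-r)\phi\psi\Big|\lesssim(y_q+m)\|\phi\|_{H^1}\|\psi\|_{H^1}.\label{prodq}
\end{gather}
If $d=2$ and $\rho\le M$, then $y_2\lesssim t$ and
\begin{equation}\label{y2}
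y_2'\lesssim\|\rho(u-U)\|_2+(\Lambda+\ell(y_2))y_2,\qquad\Big|\int(\rho-r)\phi\psi\Big|\lesssim y_2\sqrt{\ell(y_2)}\,\|\phi\|_{H^1}\|\psi\|_{H^1}.
\end{equation}
\end{lemma}

\begin{proof}
The field $\Xi$ is bounded, $g-r=\dive\Xi-m$, and $\partial_t\Xi=-\cQ(gu-rU)+\cR S_g$. Since $\cR$ maps $L^{q/2}$ to $L^q$, \eqref{geq} and \eqref{static} give
\[
\|\cR S_g\|_q\lesssim j^{1-4/p}\|\mathbf 1_{\{\rho>2M\}}\dive u\|_2\lesssim j^{1-4/p}\min\{\|\nabla u\|_2,\ A+\Lambda j\}.
\]
This proves \eqref{yqcrude}. When $\rho\le M$ we have $S_g=0$ and $m=0$, so $y_2\lesssim t$.

With the operator $\mathcal A$ of Lemma \ref{lem:A},
\[
\partial_t\Xi+U\cdot\nabla\Xi=\mathcal A(U,\Xi)+m\cQ U-\cQ(g(u-U))+\cR S_g .
\]
Let $k\in\{2,q\}$ and $l=k+\ell(y_k)$. By Lemma \ref{lem:A} and \eqref{loglip},
\[
\|\mathcal A(U,\Xi)\|_k\lesssim\Lambda y_k+\|\nabla\Pi\|_l\|\Xi\|_{kl/(l-k)}\lesssim\Lambda y_k+l\,y_k^{1-k/l}\lesssim(\Lambda+\ell(y_k))y_k .
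\]
Also $\|m\cQ U\|_k\lesssim\Lambda m$. The $L^k$ estimate for the transport equation now gives both differential inequalities.

Finally, $\int(g-r)\phi\psi=-\int\Xi\cdot\nabla(\phi\psi)-m\int\phi\psi$, and \eqref{prodq} follows from \eqref{exps}. For the last bound in \eqref{y2} we argue as in \cite{PV}. By \eqref{logs} the integral is at most $C\sqrt l\,y_2^{1-2/l}\|\phi\|_{H^1}\|\psi\|_{H^1}$, and we take $l=2+\ell(y_2)$.
\end{proof}

\section{Relative energy}\label{sec:rel}
We call $V$ a \emph{test field} if, on every interval $[s,T]$ with $s>0$, it is bounded and satisfies $\partial_tV\in L^2_tL^p_x$, $\dive V\in L^2_tL^\infty_x$, and $\nabla V\in L^2_tL^k_x$ for all $k<\infty$. For such a field we set
\[
\cE_V(t):=\frac12\int\rho_0|u_0|^2-\int_0^t\Big(a(u,u)-\int P(g)\dive u\Big)-\int\rho u\cdot V(t)+\frac12\int\rho|V(t)|^2 .
\]

\begin{lemma}\label{lem:EV}
There is a constant $C_0$ such that, for almost every $t$,
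\begin{equation}\label{coerc}
\|\sqrt\rho\,(u-V)\|_2^2+\cH\lesssim\cE_V+C_0j^2 .
\end{equation}
If $\rho\le M$ and \eqref{energy} is an equality, then $\cE_V=\frac12\|\sqrt\rho\,(u-V)\|_2^2$. In all cases $\cE_V$ is locally absolutely continuous on $(0,T]$, and
\begin{equation}\label{EVid}
\cE_V'+a(u,u-V)=-\int\rho(u-V)\cdot(\partial_tV+u\cdot\nabla V)+\int P(g)\dive(u-V)-\int(P(\rho)-P(g))\dive V .
\end{equation}
\end{lemma}

\begin{proof}
Subtract from \eqref{energy} the identity \eqref{internal} for the pressure $P\circ\chi$. This gives
\[
\frac12\|\sqrt\rho\,(u-V)\|_2^2+\int h_\infty(\rho)\le\cE_V,\qquad h_\infty(z):=z\int_{2M}^z\frac{P(\zeta)-P(\chi(\zeta))}{\zeta^2}\,d\zeta ,
\]
with equality if \eqref{energy} is an equality. The function $h_\infty$ vanishes on $[0,2M]$. By \eqref{growth}, $h_\infty(z)\ge cz^\gamma-C$ for $z>2M$. So \eqref{coerc} follows from \eqref{static}.

To obtain \eqref{EVid}, test the momentum equation with $V_n$ and the continuity equation with $|V_n|^2/2$, and let $n\to\infty$. We have $\rho\in L^\infty_tL^\gamma_x$ and $\rho u\in L^\infty_tL^{(2\gamma')'}_x$. Since $2\gamma'<p$, also $\rho u\otimes u\in L^2_tL^k_x$ for some $k>1$. Hence the inertial terms converge. The pressure term converges by dominated convergence.
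\end{proof}

We now choose the corrected velocity of \cite{PV},
\[
Z:=\nu^{-1}\cR(\tP-P(r)),\qquad V:=U+Z=W+\nu^{-1}\cR\tP,\qquad v:=u-V .
\]
By Proposition \ref{prop:reg}, \eqref{LamGam} and the equation for $\tP$, $V$ is a test field, and $\|\dive V\|_\infty\lesssim\Lambda$. We write $\cE=\cE_V$ and $E=\|\sqrt\rho\,v\|_2^2$. Note that $\|v\|_{H^1}\lesssim E^{1/2}+\|\nabla v\|_2$ by \eqref{poinc}.

\begin{lemma}\label{lem:rel}
We have
\begin{gather}
\|Z\|_p+\|\sqrt\rho\,Z\|_2\lesssim j+x,\qquad A\lesssim\|\nabla v\|_2+j+x,\label{Z}\\
j'\lesssim\|\nabla v\|_2+\Lambda j+\Gamma x,\qquad x'\lesssim\|\nabla v\|_2+E^{1/2}+j+(\Lambda+\ell(x))x,\label{jx2}\\
\cE'+c\|\nabla v\|_2^2\le C\Lambda(E+\cH+j^2+x^2)+C\Gamma xE^{1/2}+|I|,\qquad I:=\int(\rho-r)\dot U\cdot v .\label{rel}
\end{gather}
\end{lemma}

\begin{proof}
Let $c_0=\int(\tP-P(r))$. By \eqref{static}, $\|Z\|_p+|c_0|\lesssim j+x$. We also have $\|\sqrt\rho\,f\|_2\lesssim\|f\|_{2\gamma'}$ for every $f$, and $\nu\dive v=\nu\dive u-\tP-G+c_0$. This proves \eqref{Z}, and \eqref{jx2} then follows from \eqref{jx}.

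Since $\cL V=r\dot U+\nabla\tP$, we have $a(V,v)=-\int r\dot U\cdot v+\int\tP\dive v$. So \eqref{EVid} becomes
\[
\cE'+a(v,v)=-\int\rho v\cdot(v\cdot\nabla W+\mathcal N)-I+\int(P(g)-\tP)\dive v-\int(P(\rho)-P(g))\dive V,
\]
where $\mathcal N=\partial_tV+u\cdot\nabla V-\dot U-v\cdot\nabla W$. The last two integrals are bounded by $Cj\|\nabla v\|_2$ and $C\Lambda\cH$.

To compute $\mathcal N$, we use $u-U=v+Z$, $\tP-P(r)=\nu\dive Z+c_0$ and
\[
\nu\partial_tZ=-\cQ(\tP u-P(r)U)+\cR(\tS-S).
\]
We find
\[
\mathcal N=Z\cdot\nabla V+\mathcal A(U,Z)+\frac1\nu\Big(v\cdot\nabla\cR\tP-\cQ\big(\tP(v+Z)\big)-c_0\cQ U+\cR(\tS-S)\Big).
\]
Since $2\gamma'<p$, H\"older's inequality, \eqref{LamGam}, \eqref{static} and Lemma \ref{lem:A} give
\[
\|\sqrt\rho\,\mathcal N\|_2\lesssim\|\mathcal N\|_{2\gamma'}\lesssim\|v\|_p+A+\Lambda(j+x)+\Gamma x .
\]
Young's inequality yields \eqref{rel}.
\end{proof}

\section{Proof of the main results}\label{sec:main}
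We first record a reduction. Suppose that $\rho$ is bounded and satisfies \eqref{energy}. We then choose $M$ to bound both densities, and modify $P$ on $(M,\infty)$ so that \eqref{growth} holds with $\gamma=2$. Neither solution is affected, and $(\rho,u)$ is a finite energy solution by \cite{DL}. In this case $g=\rho$ and $m=\cH=0$.

In each proof we show that $\cE$, $j$, $x$ and one of the $y_k$ vanish. This is enough. Indeed, it gives $m=0$, $\rho=r$, $Z=0$, $E=\cH=0$ and $I=0$. Then \eqref{rel} gives $\nabla v=0$, so $v=0$ and $u=U$.

\subsection{Proof of Theorem \ref{thm:A}}
Proposition \ref{prop:reg} with $\sigma=0$ applies to both solutions, so both conserve energy. We make the reduction above and take $\vt=1/3$, so that $p=8$. Then $\cE=E/2$. We write $y=y_2$. The functions
\[
\|u\|_{H^1}^2,\qquad\|U\|_{H^1}^2,\qquad t\|\sqrt r\,\dot U\|_2^2,\qquad t^2\|\dot U\|_{H^1}^2,\qquad t^{1/4}\Gamma
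\]
are integrable, the last one by \eqref{weights}. Applying \eqref{logs} to $\nabla W$ with $R=t^{-2}$, we get
\[
\Lambda\lesssim1+\sqrt{\ell(t)}\,\|\sqrt r\,\dot U\|_2+t\|\dot U\|_{H^1}\lesssim\sqrt{b\,\ell(t)/t},\qquad\text{so }\Lambda\in\cK .
\]

\medskip\noindent\textit{Step 1: an estimate in $H^{-1}$.} Let $\delta u=u-U$ and $\mathsf e=\|\sqrt\rho\,\delta u\|_2$. For $t>0$,
\[
\partial_t(\rho\,\delta u)+\dive(\rho\,\delta u\otimes u)-\cL\delta u=f:=-(\rho-r)\dot U-\rho\,\delta u\cdot\nabla U-\nabla(P(\rho)-P(r)).
\]
Put $\bar c=\int\rho\,\delta u$ and $w=\delta u-\bar c$. The two solutions have the same total momentum, so $\bar c=-\int(\rho-r)U$ and $|\bar c|\le y\|\nabla U\|_2$. Also $\mathsf e^2=\|\sqrt\rho\,w\|_2^2+|\bar c|^2$. Define $\phi$ and $N$ by
\[
-\cL\phi=\rho w,\qquad\int\rho\phi=0,\qquad N^2=a(\phi,\phi).
\]
We test the equation for $\rho w$ with $\phi$. The term containing $\bar c\,'$ vanishes by the normalization of $\phi$, and we obtain
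\begin{equation}\label{Neq}
\frac12(N^2)'+\|\sqrt\rho\,w\|_2^2=-\int\cL\phi\cdot(u\cdot\nabla\phi)+\langle f,\phi\rangle .
\end{equation}
By \eqref{poinc}, $\|\phi\|_{H^1}\lesssim N$. Moreover
\[
\|\phi\|_{H^2}\lesssim\|\sqrt\rho\,w\|_2\le\mathsf e\lesssim1+\|U\|_{H^1}\lesssim t^{-1/2}.
\]
We use \eqref{logs} with $R=t^{-3}$ and with $k=4\ell(t)$. This gives $\|\phi\|_\infty\lesssim\sqrt{\ell(t)}\,(N+t)$ and
\[
\||\dot U||\nabla\phi|\|_2\lesssim\sqrt k\,\|\dot U\|_{H^1}N^{1-4/k}\|\nabla\phi\|_4^{4/k}\lesssim\sqrt{\ell(t)}\,\|\dot U\|_{H^1}(N+t).
\]
Since $\int(\rho-r)\dot U\cdot\phi=-\int\Xi\cdot\nabla(\dot U\cdot\phi)$, it follows that
\[
|\langle f,\phi\rangle|\lesssim\sqrt{\ell(t)}\,\big(y\|\dot U\|_{H^1}+\mathsf e\|\nabla U\|_2\big)(N+t)+N .
\]
We bound the convective term in \eqref{Neq} by \eqref{conv}, with $u$ in place of $U$. From \eqref{y2} and $y^2\ell(y)\lesssim\ell(t)(y^2+t^3)$ we also get
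\[
(y^2/t)'\le-y^2/t^2+Cy\,\mathsf e/t+C(\Lambda+\ell(y))y^2/t\lesssim\mathsf e^2+(\Lambda+\ell(t))(y^2/t+t^2).
\]
Let $L=N^2+\kappa y^2/t+t^2$, with $\kappa>0$ small enough to absorb the term $\mathsf e^2$. We arrive at
\begin{equation}\label{Lineq}
L'+c\,\mathsf e^2\lesssim\Theta L+L^{1/2},\qquad\Theta=b\,\ell(t)+\sqrt{b\,\ell(t)/t}\in\cK .
\end{equation}

Next we check that $L$ vanishes at $t=0$ with a power rate. Since $\|\rho u\otimes u\|_2\lesssim\|\sqrt\rho\,u\|_2^{1/2}\|u\|_6^{3/2}$, and likewise for $(r,U)$, the momentum equations give $\|\rho u-rU\|_{H^{-1}}\lesssim t^{1/4}$. By \eqref{y2} and $y\lesssim t$,
\[
\|(\rho-r)U\|_{H^{-1}}\lesssim t\sqrt{\ell(t)}\,\|U\|_{H^1}\lesssim t^{1/4}.
\]
Thus $N\lesssim\|\rho\,\delta u\|_{H^{-1}}\lesssim t^{1/4}$ and $L\lesssim t^{1/2}$. Gronwall's lemma for $L^{1/2}$ now gives, for small $\eps>0$,
\[
L^{1/2}(t)\lesssim s^{-\eps}L^{1/2}(s)+\int_s^t\tau^{-\eps}d\tau .
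\]
Letting $s\to0$ we get $L\lesssim t^{2-2\eps}$. Then \eqref{Lineq} gives $\int_t^{2t}\mathsf e^2\lesssim t^{2-3\eps}$. Hence there are times $s_i\to0$ with
\begin{equation}\label{headA}
\mathsf e(s_i)^2+y(s_i)^2/s_i^2\lesssim s_i^{1/2}.
\end{equation}

\medskip\noindent\textit{Step 2: the energy level.} With a new small $\kappa>0$, set
\[
\cF=\frac E2+j^2+X+\kappa Y,\qquad X=\frac{x^2}{\sqrt t},\qquad Y=\frac{y^2}{t^2}.
\]
By \eqref{headA}, \eqref{Z} and \eqref{apriori} with $\sigma=0$, we have $\cF(s_i)\lesssim s_i^{1/4}$. From \eqref{jx2}, \eqref{y2} and Young's inequality,
\begin{align*}
(j^2+X)'&\le\eps\|\nabla v\|_2^2+C_\eps(\Lambda+t^{1/4}\Gamma+t^{-1/2})\cF+C\ell(x)X,\\
Y'&\le C(E+j^2+x^2)/t+C(\Lambda+\ell(y))Y,\\
|I|&\le\eps\|v\|_{H^1}^2+C_\eps t^2\|\dot U\|_{H^1}^2\,\ell(y)Y .
\end{align*}
In the second line we used the negative term $-2Y/t$ that comes from the weight. In \eqref{rel} we have $\Gamma xE^{1/2}\lesssim t^{1/4}\Gamma\cF$. Since $\ell(x)\lesssim\ell(X)+\ell(t)$ and $\ell(y)\lesssim\ell(Y)+\ell(t)$, summing gives
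\[
\cF'\le(C_1\kappa/t+\Theta)\cF+b\,\cF\ell(\cF),
\]
where $C_1$ does not depend on $\kappa$. We take $C_1\kappa<1/4$. Lemma \ref{lem:gronwall} gives $\cF\equiv0$.\qed

\subsection{Proof of Theorem \ref{thm:B}}
For the last assertion of the theorem we make the reduction described at the start of this section. If $d=3$, then $\vt=1/2$ and $p=6>2\gamma'$. If $d=2$, we may assume $s<1$, and we choose $\vt$ with $\gamma'\vt<s$; again $p>2\gamma'$.

In both cases $u_0\in H^\vt$, and Proposition \ref{prop:reg} applies with $\sigma=\vt$. By \eqref{weights}, $\Lambda,\Gamma\in\cK$. We write $y=y_q$ and, for a small $\kappa>0$, set
\[
\cF=\cE+C_0j^2+\kappa(X+Y),\qquad X=\frac{j^2+x^2}t,\qquad Y=\frac{y^2}{t^{2-\vt}} .
\]
By \eqref{coerc}, $E+\cH+\kappa(X+Y)\lesssim\cF$, with a constant independent of $\kappa$.

\medskip\noindent\textit{Step 1: the initial layer.} For small $\tau>0$, let $\phi$ be the truncation of $u_0$ to frequencies below $\tau^{-1/2}$. Then
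\[
\|u_0-\phi\|_2+\tau^{1/2}\|\nabla\phi\|_2\lesssim\tau^{\vt/2},\qquad\|\phi\|_q\lesssim1 .
\]
Moreover $\delta:=\tau^{1/2}\|\phi\|_\infty+\tau\|\nabla\phi\|_\infty\to0$ as $\tau\to0$, by Bernstein's inequality and the density of smooth functions in $H^{d/2-1}$. Put
\[
\mathsf M=\operatorname*{ess\,sup}_{(0,\tau)}\big(\|\sqrt\rho\,(u-\phi)\|_2^2+\cH\big)+\int_0^\tau\|\nabla u\|_2^2<\infty .
\]
By \eqref{crude} and \eqref{hoff}, $m\lesssim j^2\lesssim\tau(\mathsf M+\tau^\vt)$ on $(0,\tau)$. Splitting $\rho=g+(\rho-g)$, we get on this interval
\[
\tau\|\sqrt\rho\,\phi\cdot\nabla\phi\|_2\lesssim\tau\|\phi\|_\infty\big(\|\nabla\phi\|_2+m^{1/2}\|\nabla\phi\|_\infty\big)\lesssim\tau^{\vt/2}+\delta\,\mathsf M^{1/2}.
\]
The identity \eqref{EVid} with $V=\phi$ holds down to $t=0$, where $\cE_\phi(0)=\frac12\|\sqrt{\rho_0}(u_0-\phi)\|_2^2$. Integrating it, we find for $t\le\tau$
\[
\cE_\phi(t)+\int_0^ta(u,u)\lesssim\tau^\vt+\tau^{\vt/2}\mathsf M^{1/2}+\delta\,\mathsf M .
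\]
With \eqref{coerc}, this gives for small $\tau$
\begin{equation}\label{layer}
\mathsf M\lesssim\tau^\vt,\qquad\cE_\phi\lesssim\tau^\vt\ \text{ on }(0,\tau).
\end{equation}
The same bound on $\mathsf M$ holds for $(r,U)$, which is itself a finite energy solution.

By \eqref{apriori} and \eqref{exps} we now have
\begin{equation}\label{jsmall}
j\lesssim t^{(1+\vt)/2},\qquad j^{1-4/p}\lesssim t^{(1-\vt)/2},\qquad X\lesssim t^{\vt/2}.
\end{equation}
By \eqref{exps} and Young's inequality, every $w\in H^1$ satisfies
\begin{equation}\label{gw}
\|gw\|_q\lesssim\tau^{(1-\vt)/2}\big(\tau^{-1/2}\|\sqrt\rho\,w\|_2+\|w\|_{H^1}\big)\qquad\text{for all }\tau>0 .
\end{equation}
Taking $w=u-\phi$ and using \eqref{layer}, we get $\int_0^\tau\|gu\|_q\lesssim\tau$. In the same way $\int_0^\tau\|rU\|_q\lesssim\tau$. So \eqref{yqcrude} gives $y\lesssim t$ and $Y\lesssim t^\vt$.

For $t\in(\tau/2,\tau)$ we have $\|U-\phi\|_{H^1}^2\lesssim\tau^{\vt-1}$ and $\|U-\phi\|_\infty^2\lesssim\tau^{-1}$. By \eqref{Z} and \eqref{prodq},
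\[
\int\rho|V-\phi|^2\lesssim j^2+x^2+\int r|U-\phi|^2+(y+m)\|U-\phi\|_{H^1}^2+m\|U-\phi\|_\infty^2\lesssim\tau^\vt .
\]
Since $\cE=\cE_\phi-\int\rho(u-\phi)\cdot(V-\phi)+\frac12\int\rho|V-\phi|^2$, we conclude that
\begin{equation}\label{headB}
\cF(t)\lesssim t^{\vt/2}\qquad\text{for small }t .
\end{equation}

\medskip\noindent\textit{Step 2: the auxiliary quantities.} We use \eqref{jx2}. For $X$ we also use the negative term $-X/t$ that comes from the weight. This gives
\begin{align*}
(C_0j^2)'&\le\eps\|\nabla v\|_2^2+C_\eps(\Lambda+\Gamma)X,\\
X'&\lesssim\|\nabla v\|_2^2+E+(\Lambda+\Gamma)X+\ell(x)x^2/t .
\end{align*}
In \eqref{yq} we insert \eqref{Z}, \eqref{jsmall}, and \eqref{gw} with $w=v$ and $\tau=t$. We obtain
\[
Y'\le-\frac Yt+C\sqrt{\frac Yt}\Big(\sqrt{\frac Et}+\|\nabla v\|_2+\sqrt X\Big)+C\Lambda\sqrt{XY}+C(\Lambda+\ell(y))Y ,
\]
and hence
\[
Y'\lesssim\|\nabla v\|_2^2+\frac Et+\Lambda(X+Y)+\ell(y)Y .
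\]
As in the previous proof, $\ell(x)x^2/t+\ell(y)Y\lesssim_\kappa\ell(t)\cF+\cF\ell(\cF)$.

\medskip\noindent\textit{Step 3: the term $I$.} Write $I=I_1+I_2$, with $I_1=\int(g-r)\dot U\cdot v$ and $I_2=\int(\rho-g)\dot U\cdot v$. We have $m\lesssim j^2\le tX$ and $m^2\lesssim t^2X$. By \eqref{prodq},
\[
|I_1|\le\eps\|v\|_{H^1}^2+C_\eps t^{2-\vt}\|\dot U\|_{H^1}^2(X+Y),
\]
and the coefficient is integrable. If $\rho\le M$, then $I_2=0$. Otherwise we distinguish the two dimensions.

If $d=3$, then
\[
|I_2|\le m^{1/2}E^{1/2}\|\dot U\|_\infty\lesssim t^{1/2}\|\dot U\|_\infty(E+X),
\]
and $t^{1/2}\|\dot U\|_\infty\in\cK$ by Lemma \ref{lem:third}.

If $d=2$, let $\theta=\vt/(\gamma-1)$, so that $\theta+\vt=\gamma'\vt<s$. By interpolation,
\[
\int(\rho-g)^{1+\vt}\le m^{1-\theta}\cH^\theta\lesssim_\kappa t^{1-\theta}\cF .
\]
H\"older's and Young's inequalities give
\[
|I_2|\le\|\dot U\|_p\Big(\int(\rho-g)^{1+\vt}\Big)^{\frac12}E^{\frac{1-\vt}2}\|v\|_p^\vt
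\le\eps\|v\|_{H^1}^2+C_{\eps,\kappa}\big(t^{1-\theta}\|\dot U\|_{H^1}^2\big)^{\frac1{2-\vt}}\cF .
\]
The last coefficient is bounded by a multiple of $t^{2-s}\|\dot U\|_{H^1}^2+t^{(s-1-\theta)/(1-\vt)}$. This is integrable, by Proposition \ref{prop:reg} with $\sigma=s$ and because $\theta+\vt<s$.

\medskip\noindent\textit{Step 4: conclusion.} We add the estimates of Steps 2 and 3 to \eqref{rel}. For small $\eps$ and $\kappa$ the gradient terms are absorbed, and
\[
\cF'\le(C_1\kappa/t+\Theta)\cF+C\cF\ell(\cF).
\]
The term $C_1\kappa/t$ comes only from $\kappa E/t$, so $C_1$ does not depend on $\kappa$. We take $C_1\kappa<\vt/2$. By \eqref{headB} and Lemma \ref{lem:gronwall}, $\cF\equiv0$.\qed

\appendix
\section{}
We first list the standard facts used above. Let $\varrho\ge0$ have mass at least one and be bounded in $L^\gamma$, with $\gamma>d/2$. Writing $v=(v-\int v)+\int v$ gives
\begin{equation}\label{poinc}
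\|v\|_{H^1}\lesssim\|\nabla v\|_2+\Big|\int\varrho v\Big|\lesssim\|\nabla v\|_2+\|\sqrt\varrho\,v\|_2 .
\end{equation}
For $\|f\|_\infty\le1$ and $2\le k<\infty$, Calder\'on--Zygmund theory gives
\begin{equation}\label{loglip}
\|\cR f\|_\infty\lesssim1,\qquad\|\nabla\cR f\|_k\lesssim k,\qquad|\cR f(z)-\cR f(z')|\lesssim|z-z'|\log\frac e{|z-z'|}.
\end{equation}
The maximal operator $\mathcal M$ is bounded on $L^k$ for $k>1$, and
\begin{equation}\label{maximal}
|\phi(z)-\phi(z')|\lesssim|z-z'|\big(\mathcal M|\nabla\phi|(z)+\mathcal M|\nabla\phi|(z')\big).
\end{equation}
For $d=2$, $k\ge2$ and $R>0$ we have
\begin{equation}\label{logs}
\|f\|_k\lesssim\sqrt k\,\|f\|_{H^1},\qquad\|f\|_\infty\lesssim\sqrt{\log(e+R)}\,\|f\|_{H^1}+R^{-1/2}\|f\|_{W^{1,4}} .
\end{equation}
The second bound is the Brezis--Gallouet inequality, obtained by splitting $f$ at frequency $R$.

Finally, let $(\rho,u)$ be renormalized. Let $\widehat P\in C^1$ vanish at $0$ and be constant for large arguments, and put $\widehat h(z)=z\int_1^z\widehat P(\zeta)\zeta^{-2}d\zeta$. Then
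\begin{equation}\label{internal}
\int\widehat h(\rho(t))=\int\widehat h(\rho_0)-\int_0^t\!\!\int\widehat P(\rho)\dive u .
\end{equation}
Indeed, $z\widehat h'-\widehat h=\widehat P$, and $\widehat h$ is affine for large $z$. If $\widehat P$ vanishes near $0$, then \eqref{internal} follows from the renormalized equation and conservation of mass. The general case follows by approximation.

The next lemma is a quantitative form of the commutator lemma of \cite{DL}.

\begin{lemma}\label{lem:comm}
For $f\in L^\infty$ and $v\in H^1$, the commutator $c^n=\dive(f_nv_n-(fv)_n)$ satisfies
\[
\|c^n\|_2\lesssim\|f\|_\infty\|\nabla v\|_2,\qquad\|c^n\|_{3/2}\lesssim\|\nabla v\|_2\sup_{|z|\le2/n}\|f(\cdot+z)-f\|_6 .
\]
In particular, if $f\in L^\infty_{t,x}$ and $v\in L^2_tH^1_x$, then $c^n\to0$ in $L^2_tL^{3/2}_x$.
\end{lemma}

\begin{proof}
If $\eta^n$ is the mollifier, then
\[
(fv)_n-f_nv_n=\frac12\iint\eta^n(\cdot-z)\,\eta^n(\cdot-z')\,(f(z)-f(z'))(v(z)-v(z'))\,dz\,dz' .
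\]
The divergence falls on the kernels and costs a factor $n$. It is compensated by $\|v(\cdot+z)-v\|_2\le|z|\|\nabla v\|_2$. Minkowski's and H\"older's inequalities give both bounds.
\end{proof}

The following identity is taken from \cite{PV}.

\begin{lemma}\label{lem:A}
Let $Z$ be a gradient field and $\mathcal A(U,Z):=U\cdot\nabla Z-\cQ(U\dive Z)$. Then $\|\mathcal A(U,Z)\|_k\lesssim\||\nabla U||Z|\|_k$ for $1<k<\infty$.
\end{lemma}

\begin{proof}
We have $U\cdot\nabla Z=\nabla(U\cdot Z)-(\nabla U)^TZ$. Also, $\dive(U\cdot\nabla Z-U\dive Z)$ is symmetric in $U$ and $Z$. Hence
\[
\mathcal A(U,Z)=-(\mathrm{Id}-\cQ)\big((\nabla U)^TZ\big)+\cQ(Z\cdot\nabla U-Z\dive U),
\]
and $\cQ$ is bounded on $L^k$.
\end{proof}

The last lemma is a variant of Yudovich's argument \cite{Yud}.

\begin{lemma}\label{lem:gronwall}
Let $\cF\ge0$ be continuous on $(0,T]$ and satisfy $\cF'\le(\alpha/t+\Theta)\cF+b\,\cF\ell(\cF)$, where $\alpha\ge0$, $\Theta\in\cK$ and $b\in L^1(0,T)$. If $\cF(s_i)\lesssim s_i^\beta$ along a sequence $s_i\to0$, with $\alpha<\beta\le1$, then $\cF\equiv0$.
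\end{lemma}

\begin{proof}
Since $z\ell(z)$ is increasing and $\ell$ is decreasing, $\cF\ell(\cF)\le(\cF+s_i)\ell(s_i)$. Gronwall's lemma for $\cF+s_i$ on $(s_i,t)$ gives
\[
\cF(t)\lesssim s_i^{\beta-\alpha-\int_0^tb-o(1)}\qquad\text{as }i\to\infty .
\]
So $\cF=0$ on $(0,T_0]$ whenever $\int_0^{T_0}b<\beta-\alpha$. On $[T_0,T]$ all coefficients are integrable, and Osgood's lemma applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BJ} D. Bresch and P.-E. Jabin, Global existence of weak solutions for compressible Navier--Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor, Ann. of Math. 188 (2018).
\bibitem{CDSV} T. Crin-Barat, N. De Nitti, S. \v Skondri\'c and A. Violini, Regularity aspects of Leray--Hopf solutions to the 2D inhomogeneous Navier--Stokes system and applications to weak-strong uniqueness, arXiv:2412.13828.
\bibitem{CDL} G. Crippa and C. De Lellis, Estimates and regularity results for the DiPerna--Lions flow, J. Reine Angew. Math. 616 (2008).
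\bibitem{DFP} R. Danchin, F. Fanelli and M. Paicu, A well-posedness result for viscous compressible fluids with only bounded density, Anal. PDE 13 (2020).
\bibitem{DM} R. Danchin and P. B. Mucha, Compressible Navier--Stokes equations with ripped density, Comm. Pure Appl. Math. 76 (2023).
\bibitem{Des} B. Desjardins, Regularity of weak solutions of the compressible isentropic Navier--Stokes equations, Comm. Partial Differential Equations 22 (1997).
\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989).
\bibitem{FM} F. Fanelli and M. E. Mart\'inez-Martini, Local well-posedness for viscous heat-conducting fluids with discontinuous densities, arXiv:2611.11661.
\bibitem{FJN} E. Feireisl, B. J. Jin and A. Novotn\'y, Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier--Stokes system, J. Math. Fluid Mech. 14 (2012).
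\bibitem{FNP} E. Feireisl, A. Novotn\'y and H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, J. Math. Fluid Mech. 3 (2001).
\bibitem{Ger} P. Germain, Weak-strong uniqueness for the isentropic compressible Navier--Stokes system, J. Math. Fluid Mech. 13 (2011).
\bibitem{HSWZ} T. Hao, F. Shao, D. Wei and Z. Zhang, Global well-posedness of inhomogeneous Navier--Stokes equations with bounded density, arXiv:2406.19907.
\bibitem{Has} B. Haspot, Existence of global strong solutions in critical spaces for barotropic viscous fluids, Arch. Ration. Mech. Anal. 202 (2011).
\bibitem{Hoff95} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, J. Differential Equations 120 (1995).
\bibitem{Hoff02} D. Hoff, Dynamics of singularity surfaces for compressible, viscous flows in two space dimensions, Comm. Pure Appl. Math. 55 (2002).
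\bibitem{Hoff06} D. Hoff, Uniqueness of weak solutions of the Navier--Stokes equations of multidimensional, compressible flow, SIAM J. Math. Anal. 37 (2006).
\bibitem{HPZ} G. Hong, H. Peng and C. Zhu, Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier--Stokes system on tori for $\gamma>4/3$, arXiv:2611.25843.
\bibitem{HLX} X. Huang, J. Li and Z. Xin, Serrin-type criterion for the three-dimensional viscous compressible flows, SIAM J. Math. Anal. 43 (2011).
\bibitem{HY} X. Huang and W. Yan, Local weak solution of the isentropic compressible Navier--Stokes equations, J. Math. Phys. 62 (2021).
\bibitem{HZ} X. Huang and H. Zhou, Non-uniqueness from the rest state for the compressible Navier--Stokes equations with classical viscosity, arXiv:2612.10536.
\bibitem{Lad} O. A. Ladyzhenskaya, Solution ``in the large'' of the nonstationary boundary value problem for the Navier--Stokes system with two space variables, Comm. Pure Appl. Math. 12 (1959).
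\bibitem{LX} Q. Lei and C. Xiong, Global existence and incompressible limit for compressible Navier--Stokes equations with large bulk viscosity coefficient and large initial data, arXiv:2507.01432.
\bibitem{Lions} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models, Oxford University Press, 1998.
\bibitem{PV} L. Pescatore and A. Violini, Uniqueness of solutions to the 2D compressible Navier--Stokes equations for bounded densities, arXiv:2610.18178.
\bibitem{Prodi} G. Prodi, Un teorema di unicit\`a per le equazioni di Navier--Stokes, Ann. Mat. Pura Appl. 48 (1959).
\bibitem{Serrin} J. Serrin, The initial value problem for the Navier--Stokes equations, in Nonlinear Problems, Univ. of Wisconsin Press, 1963.
\bibitem{Sko} S. \v Skondri\'c, Inhomogeneous 2D Navier--Stokes equations: existence, uniqueness, stability, continuity in time and energy conservation of weak solutions, arXiv:2504.16638.
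\bibitem{Vio} A. Violini, $L^2(\mathbb R^2)$ well-posedness and logarithmic Lipschitz regularity for the density patch problem, arXiv:2607.10676.
\bibitem{Wang} H. Wang, Global existence and uniqueness of Lions' weak solutions for the 2D inhomogeneous Navier--Stokes equations in bounded domains, arXiv:2610.41637.
\bibitem{Yud} V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).
\end{thebibliography}

\end{document}
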